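\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\di}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Polygonal waveguides]{Finiteness of the number of trapped modes in a polygonal waveguide}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The question of whether a wave can remain localised in a duct which is open to infinity goes back to Rellich \cite{Rel}. Take a planar domain $\Om$ which, outside a bounded set, consists of straight half-strips. The essential spectrum of $-\De$ on $\Om$ is a half-line, and a new propagating wave appears at each {\em threshold}, that is, at each eigenvalue of a cross-section. The square integrable eigenfunctions, if there are any, are called {\em trapped modes}. With Neumann conditions (acoustic waveguides) all of them are embedded in the continuous spectrum. With Dirichlet conditions (quantum waveguides) only finitely many can lie below it. One wants to know when trapped modes exist and how many there are.

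Much is known about existence. Evans, Levitin and Vassiliev \cite{ELV} found a trapped mode for a large class of symmetric obstacles, and Davies and Parnovski \cite{DP} for plates parallel to the walls. Broken strips and strips with a Neumann window were treated in \cite{ABGM} and \cite{BGRS}, and specially tuned boxes and branches in \cite{CDN} and \cite{CP}. The modes have been counted for a long obstacle by Khallaf, Parnovski and Vassiliev \cite{KPV}, and Hawkins and Parnovski \cite{HP} described their behaviour for a rectangle which almost fills the strip. All these results concern a bounded range of frequencies.

Far less is known about the total number of trapped modes. It is infinite for some rotationally symmetric waveguides and surfaces \cite{Wit,CZ,Par}, and the general upper bounds for the counting function are of Weyl type \cite{CZ,Par}. Christiansen and Datchev proved finiteness for manifolds with mild trapping of geodesics \cite{CD1} and for a class of star-shaped Dirichlet waveguides \cite{CD2}. In \cite{CD3} they gave the first example of a manifold with a cylindrical end for which the number is known to be finite and non-zero. They pointed out there that finiteness is left open in many existence theorems, among them those of \cite{ABGM,ELV,BGRS,DP}.

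In this paper we prove that {\em every waveguide with a polygonal boundary has only finitely many trapped modes}. Nothing is assumed about the angles, the symmetries or the billiard trajectories, and each side may carry either boundary condition. This settles the question for all the polygonal examples above. We also give a necessary and sufficient condition for an acoustic waveguide to have infinitely many threshold resonances. For the rectangle of \cite{HP}, the condition is that the gap is a rational fraction of the width of the strip. Finally, we show that above a certain frequency a periodic polygonal grating supports no guided waves, whatever the Bloch parameter (for the existence of such waves see \cite{BS,LM}). The exact statements are at the end of section 2.

The theorem is specific to two dimensions. If $\Om$ has one trapped mode, then by separation of variables the polyhedral waveguide $\Om\times(0,1)$ has infinitely many. Nor is there a bound for their number in terms of the number of sides, as long rectangles show \cite{KPV}. Our proof is by contradiction and gives no estimate for the highest trapped frequency.

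There are two difficulties. First, a polygon can trap rays, and for irrational angles the set of trapped rays is not understood. Secondly, a trapped mode need not be small anywhere in the half-strips, because just below a threshold it may decay arbitrarily slowly. We use only that it is exponentially small along the rays which escape. We show that this forces the diffraction at {\em every} corner to be exponentially weak. A wave which is not diffracted spreads over the whole domain without changing direction, which is impossible unless all sides are parallel or perpendicular to the half-strips. In that last case we run the argument again for the longitudinal derivative of the mode.

Several tools are borrowed. Measuring a solution by its growth in the complex domain, and propagating this information by the maximum principle, are standard in analytic microlocal analysis; see \cite{HS,Zel}. The argument with almost closed trajectories in lemma \ref{side} is adapted from Galperin, Kr\"uger and Troubetzkoy \cite{GKT}, and the estimate \eqref{ode} is a local form of one used by Burq and Zworski \cite{BZ}. These two ideas were combined by Hassell, Hillairet and Marzuola \cite{HHM} (see also \cite{CGM}) to show that eigenfunctions of a bounded polygon keep some mass near the set of all vertices. Here we start with no information at any vertex, and both arguments have to be carried through the corners.

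Section 2 reduces the problem to a flat surface with cone points and states the main theorem \ref{main}. Section 3 studies one corner, and section 4 passes to all the corners. The easier, oblique, case of the theorem is finished in section 5 and the rectangular case in section 6.

\section{Preliminaries}

A {\em polygonal waveguide} is a connected open set $\Om\subset\R^2$ whose boundary is a finite union of segments and half-lines (the {\em sides}), and which is the union of a bounded set and of finitely many disjoint half-strips bounded by sides. There is at least one half-strip. Plates are allowed, and their two faces count as different sides. Each side carries the Dirichlet or the Neumann condition. Let $L$ be the self-adjoint operator given by the form $\int|\nabla u|^2$ on the functions from $H^1(\Om)$ which vanish on the Dirichlet sides.

A {\em solution} of frequency $k>0$ is a function which lies in $H^1$ on bounded sets and satisfies $(\De+k^2)u=0$ and the boundary conditions weakly. In a half-strip let $x>0$ be the longitudinal coordinate, and let $\nu_m$, $\phi_m(y)$ be the eigenvalues and eigenfunctions of the cross-section. We call $u$ {\em non-radiating} if in every half-strip
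\begin{equation}\label{nonrad}
u=\sum_{\nu_m\ge k^2}c_m e^{-x\sqrt{\nu_m-k^2}}\phi_m(y).
\end{equation}
Trapped modes are the non-zero non-radiating solutions without terms with $\nu_m=k^2$. If such a term is present, $k^2$ is called a {\em threshold resonance}.

A bounded interval contains only finitely many eigenvalues of $L$, counted with multiplicity. Indeed, suppose that $(\nu',\nu)$ contains no thresholds, and let $u\neq0$ be a linear combination of eigenfunctions with eigenvalues in $[\nu',\nu)$. Only terms with $\nu_m\ge\nu$ occur in $u$. So the integral of $|\nabla u|^2-\nu|u|^2$ is non-negative over the half-strips, while it is negative over $\Om$. Hence it is negative over the bounded part of $\Om$. There $H^1$ is compactly embedded in $L^2$, so such $u$ form a space of finite dimension.

A {\em polygonal grating} is a connected open set $\Om\subset\R^2$ which is invariant under a shift $y\mapsto y+d$, is unbounded in $x$, and has a boundary made of finitely many segments per period. The boundary conditions are as above and periodic. A {\em guided wave} is a non-zero solution which satisfies $u(x,y+d)=e^{i\tau}u(x,y)$ for some $\tau\in\R$ and is square integrable over $\Om\cap\{0<y<d\}$.

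It is convenient to get rid of the boundary. Take four copies $\Om_{ab}$, $a,b\in\{0,1\}$, of the waveguide, or of the grating modulo its period. Glue $\Om_{0b}$ to $\Om_{1b}$ along the Dirichlet sides and $\Om_{a0}$ to $\Om_{a1}$ along the Neumann sides, orient $\Om_{ab}$ by the sign $(-1)^{a+b}$, and keep one connected component. The result is a {\em flat surface} $X$. By this we mean a connected oriented surface which is Euclidean except at finitely many cone points, and which is the union of a compact set containing these points and of a finite non-empty family of {\em ends} $\{x>0,\ y\in\R/\ell\Z\}$. The length $\ell$ may depend on the end. We write $X^\circ$ for $X$ without the cone points, and $X_R$ for $X$ without the parts $x>R$ of the ends.

If we put $(-1)^au$ on $\Om_{ab}$, a solution on $\Om$ becomes a solution on $X$: it satisfies $(\De+k^2)u=0$ on $X^\circ$ and lies in $H^1$ near the cone points. To include gratings, we allow $u$ to be a section of a flat Hermitian line bundle over $X$. This only means that near each point, cone points included, $u$ is a function defined up to a constant factor of modulus one. Such factors will play no role. A solution on $X$ is {\em non-radiating} if in each end it has the form
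\begin{equation}\label{end}
\sum_{|\eta|\ge k}c_\eta e^{i\eta y-\ka_\eta x},\qquad \ka_\eta=\sqrt{\eta^2-k^2},
\end{equation}
where $\eta$ runs through a coset of $(2\pi/\ell)\Z$ determined by the bundle. Non-radiating solutions on waveguides and guided waves on gratings give rise to such solutions.

\begin{thm}\label{main}
\textup{(i)} For every polygonal waveguide, the eigenfunctions of $L$ span a space of finite dimension.

\textup{(ii)} For every polygonal waveguide there is $K$ with the following property. If $u\ne0$ is a non-radiating solution with $k>K$, then all the half-strips are parallel and $u=A\cos ky+B\sin ky$ in $\Om$, where $y$ is the coordinate across them.

\textup{(iii)} For every polygonal grating there is $K$, independent of $\tau$, such that there are no guided waves with $k>K$.
\end{thm}

\begin{cor}
A polygonal waveguide with Neumann conditions has infinitely many threshold resonances if and only if, after a rotation, all the half-strips are horizontal, every side is horizontal or vertical, and the differences between the heights of the horizontal sides are commensurable.
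\end{cor}

Indeed, $\cos k(y-y_0)$ satisfies the Neumann conditions exactly when every side is vertical or lies on a line on which $k(y-y_0)\in\pi\Z$. If this holds for $k$, it holds for all multiples of $k$. We shall obtain theorem \ref{main} from the following statement.

\begin{thm}\label{surf}
For every flat surface $X$ there is $K$ such that, for any flat Hermitian line bundle, each non-radiating solution with $k>K$ is independent of $x$ in every end.
\end{thm}

Solutions are real analytic in the connected set $\Om$. So a solution which is independent of $x$ in one half-strip is independent of $x$ throughout, and it vanishes if the same is true for a second direction. This gives (ii). Such a solution is square integrable only if it is zero, which gives (iii) and, by the remark on bounded intervals, (i). It remains to prove theorem \ref{surf}.

\section{One corner}

From now on $k$ runs through a sequence tending to infinity, and all functions and bundles depend on $k$. The constants $c,C>0$ do not depend on $k$. A quantity is {\em exponentially small} if it is $O(e^{-ck})$, and {\em negligible} if it is $O(k^{-N})$ for every $N$.

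Near a cone point of angle $\beta$ we use polar coordinates $(r,\theta)$ with $\theta\in\R$, so that functions are $\beta$-periodic in $\theta$. A sequence $f$ is {\em admissible} if $(\De+k^2)f=0$ on $X^\circ$, $\|f\|_{L^2(X_1)}=1$, $f$ has the form \eqref{end} in the ends, and near each cone point
\begin{equation}\label{bessel}
f=\sum_{\si\in(2\pi/\beta)\Z,\ \si>-1}J_\si(kr)\bigl(a_\si^+e^{i\si\theta}+a_\si^-e^{-i\si\theta}\bigr),\qquad a_0^-=0.
\end{equation}
Solutions from $H^1$ have this form with $\si\ge0$. The negative orders will be needed in section 6. The norm of \eqref{end} over a cross-section does not increase with $x$. Hence $f$ is bounded in $L^2(X_R)$ for each $R$, and
\begin{equation}\label{coef}
\sum|c_\eta|^2e^{-2\ka_\eta}\le C.
\end{equation}

Our aim is to show that near a cone point $f$ is exponentially close to a solution in the plane. We begin by saying what it means for $f$ to be exponentially small along a ray.

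\begin{lem}\label{growth}
A solution $g$ of $(\De+k^2)g=0$ in a disc $B=B(z_0,4r)\subset\R^2$ extends holomorphically to the set of $\zeta\in\C^2$ with $|\re\zeta-z_0|<r$, $|\im\zeta|<r$, and for $k\ge2$
\[
|g(\zeta)|\le k^Ce^{k|\im\zeta|}\|g\|_{L^2(B)}.
\]
\end{lem}

\begin{proof}
Let $\chi\in C_0^\infty(B)$ equal $1$ on $B(z_0,3r)$. For real $\zeta\in B(z_0,r)$,
\[
g(\zeta)=-\frac i4\int H_0^{(1)}(k\varrho)\,\bigl([\De,\chi]g\bigr)(z)\,dz,\qquad \varrho^2=(\zeta_1-z_1)^2+(\zeta_2-z_2)^2 .
\]
For the complex $\zeta$ in question and $z\in\supp\nabla\chi$ we have $\re\varrho^2\ge3r^2$ and $(\im\varrho)^2=\frac12(|\varrho^2|-\re\varrho^2)\le|\im\zeta|^2$. So the integral is holomorphic. The bound follows from $|H_0^{(1)}(k\varrho)|\le Ce^{k|\im\varrho|}$ and interior estimates for $\nabla g$.
\end{proof}

We use the two constants theorem \cite[\S4.3]{Ran} in the following form. Suppose that functions holomorphic in a fixed plane domain are bounded by $k^C$, and are exponentially small on a fixed disc, or on a fixed straight piece of the boundary up to which they are continuous. Then they are exponentially small on every compact subset of the domain.

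Let $S$ be the bundle of unit tangent vectors of $X^\circ$. A vector $(z,\xi)\in S$ is {\em dark} if, in Cartesian coordinates near $z$ and for some small $b>0$, the function $e^{-k|\im\zeta|}f(\zeta)$ is exponentially small uniformly in neighbourhoods of the two points $z\pm ib\xi$. Let $W\subset S$ be the set of vectors which are not dark.

\begin{lem}\label{prop}
The definition does not depend on the small number $b$. The set $W$ is closed, and invariant under $\xi\mapsto-\xi$ and under the geodesic flow on $X^\circ$. Over the part $x>2$ of an end, it contains no vectors other than $\pm\di_y$.
\end{lem}

\begin{proof}
For $(z',\xi')$ near $(z,\xi)$, the function $t\mapsto e^{-ikt}f(z'+t\xi')$ is holomorphic and bounded by $k^C$ in a rectangle $|\re t|<r$, $-r<\im t<0$. If it is exponentially small near $t=-ib$, then it is so on all compact subsets of the rectangle, uniformly in $(z',\xi')$. The map $(z',\xi',t)\mapsto z'+t\xi'$ to $\C^2$ is open where $\im t\ne0$. The same applies to $-\xi$. This proves the independence of $b$ and the invariance under the flow. Closedness and symmetry are clear.

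In an end we have $|\eta|\le k+\ka_\eta$, and so $\sum e^{-\ka_\eta}\le C$. For $\re x>2$ and $|\im y|<1/2$, \eqref{coef} gives
\[
|f(x,y)|\le e^{k|\im y|}\sum|c_\eta|e^{-3\ka_\eta/2}\le Ce^{k|\im y|}.
\]
Thus $\xi$ is dark unless $\xi=\pm\di_y$.
\end{proof}

A cone point $P$ is {\em transparent} if for some $\theta_0$ the radial rays $\theta=\theta_0$ and $\theta=\theta_0+\pi$ both consist of dark vectors. Put $p(r,\theta)=(r\cos\theta,r\sin\theta)$, and let $D_r\subset\R^2$ be the disc of radius $r$ centred at $0$.

\begin{lem}\label{corner}
Let $f$ be admissible and $P$ transparent. Then there are $r_0>0$ and solutions $v$ of $(\De+k^2)v=0$ in $D_{r_0}$ such that, for every $\Theta$,
\begin{equation}\label{planar}
\|f-v\circ p\|_{L^2(r<r_0,\ |\theta|<\Theta)}\quad\text{is exponentially small.}
\end{equation}
\end{lem}

\begin{proof}
We need the following bounds for $\si\ge0$, complex $z$ and real $x>0$:
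\begin{gather}
|J_\si(z)|\le e^{|\im z|}\min\Bigl(2,\frac{|z/2|^\si}{\Gamma(\si+1)}\Bigr),\label{B1}\\
|Y_\si(x)|+|Y_\si'(x)|\le C\quad(x\ge\si+2),\label{B2}\\
J_\si(x)\ge \frac{e^{-\si/8}(x/2)^\si}{\Gamma(\si+1)}\quad(x\le\si/2),\label{B3}\\
I_\si(x)\ge c\,x^{-1}2^{-\si}e^x\quad(x\ge2\si+2).\label{B4}
\end{gather}
They come from standard formulae \cite{Wat}. The first two follow from Poisson's integral, from Schl\"afli's integral
\begin{equation}\label{schl}
J_\si(z)=\frac1\pi\int_0^\pi\cos(z\sin t-\si t)\,dt-\frac{\sin\pi\si}\pi\int_0^\infty e^{-z\sinh t-\si t}dt
\end{equation}
($\re z>0$) and its analogue for $Y_\si$, and from $J_\si(e^{\pm i\pi}z)=e^{\pm i\pi\si}J_\si(z)$. The third follows from the product over the zeros $j_{\si,n}$ of $J_\si$, since $j_{\si,n}>\si$ and $\sum_n j_{\si,n}^{-2}=1/(4\si+4)$. For the fourth, keep the term of index $[x/2]$ in the power series of $I_\si$. For the finitely many orders $\si\in(-1,0)$ we use instead the usual asymptotics at large argument.

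{\em Step 1: continuation in $r$.} Take $r_1$ so small that \eqref{bessel} holds for $r<8r_1$. By interior estimates, $|f|+|\nabla f|\le k^C$ for $r_1\le r\le4r_1$. For $\si\le3kr_1$, take the Wronskian of a Fourier coefficient of $f$ with $Y_\si(kr)$ at $r=4r_1$ (with $J_{-\si}(kr)$ if $0<|\si|<1$). By \eqref{B2} this gives $|a^\pm_\si|\le k^C$. For $\si>3kr_1$, use \eqref{B3} at $r=r_1$ and \eqref{B1} to get
\begin{equation}\label{tail}
|a_\si^\pm J_\si(kr)|\le k^C2^{-\si}e^{k|\im r|},\qquad |r|\le r_1/4.
\end{equation}
So for real $\theta$ the series \eqref{bessel} is holomorphic in $r$ in the region $r_1/16<|r|<r_1/4$, $|\arg r|<\pi$. There the sum of the moduli of its terms is at most $k^Ce^{k|\im r|}$. Near the positive axis it coincides with the extension from lemma \ref{growth} at $\zeta=(r\cos\theta,r\sin\theta)$.

Let $b=r_1/8$, and apply the two constants theorem to $e^{-ikr}f(r,\theta)$ in the lower half of this region and to $e^{ikr}f(r,\theta+\pi)$ in the upper half. As both rays are dark,
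\begin{equation}\label{both}
|f(-ib,\theta)|+|f(ib,\theta+\pi)|\le e^{k(b-c)}
\end{equation}
for $\theta$ in an interval around $\theta_0$.

{\em Step 2: the diffracted wave.} Put $h(\theta)=f(-ib,\theta)-f(ib,\theta+\pi)$. Since $J_\si(\pm ix)=e^{\pm i\pi\si/2}I_\si(x)$, all terms with $a_\si^-$ cancel, and
\[
h(\theta)=\sum_\si a_\si^+(1-e^{2\pi i\si})\,e^{-i\pi\si/2}I_\si(kb)\,e^{i\si\theta}.
\]
Thus $e^{-kb}h$ is $\beta$-periodic, holomorphic and bounded by $k^C$ in the strip $0<\im\theta<2$. By \eqref{both} it is exponentially small on a piece of the boundary, and hence on the line $\im\theta=1$. Computing Fourier coefficients on this line and using \eqref{B4}, we get
\[
|a_\si^+(1-e^{2\pi i\si})|\le k^C(2e)^\si e^{-ck},\qquad \si\le kb/2-1.
\]
The substitution $\theta\mapsto-\theta$ gives the same for $a_\si^-$. Let $n(\si)$ be an integer nearest to $\si$. Then for some $\ep>0$
\begin{equation}\label{near}
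|a_\si^\pm|\,|\si-n(\si)|\le e^{-ck},\qquad\si\le\ep k.
\end{equation}

{\em Step 3: the plane solution.} Let $v$ be the sum of the terms of \eqref{bessel} with $0\le\si\le\ep k$, with $\si$ replaced by $n(\si)$ in the Bessel function and in the exponentials. This is a solution in the whole plane. The positive orders $\si$ are at least $2\pi/\beta$, so \eqref{schl} gives $|J_\si(x)-J_{n(\si)}(x)|\le C|\si-n(\si)|$ for all $x>0$. By \eqref{near}, the replacement causes an exponentially small error for $|\theta|<\Theta$. The terms with $\si<0$ are exponentially small in $L^2$, also by \eqref{near}. Finally, if $r<r_0:=\min(\ep/e,r_1/4)$, then \eqref{B1} and \eqref{tail} bound each term with $\si>\ep k$ by $k^C2^{-\si}$. This proves the lemma.
\end{proof}

Note that no arithmetic condition on $\beta$ was needed.

\section{Several corners}

In this section we show that all cone points are transparent. The argument is purely geometric.

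We continue a geodesic which hits a cone point so that it makes the angle $\pi$ on its left. This defines an invertible flow $\varphi_t$ on $S$ (apart from the isolated moments when the orbit is at a cone point), and $p$ maps its orbits to straight lines. Let $\de>0$ be so small that the discs $r<3\de$ around the cone points are embedded and disjoint. We decrease $\de$ when necessary.

A closed set $F\subset S$ is {\em planar} at $P$ if for $0<r<3\de$, $\theta\in\R$ it is the preimage under $dp$ of a relatively closed set $F_P$ of unit vectors over $D_{3\de}$, and $F_P$ is invariant under motion along straight lines in this disc. The set $W$ is planar at each transparent point. Indeed, by \eqref{planar} and lemma \ref{growth} the dark vectors of $f$ and of $v$ correspond under $dp$, and the first part of the proof of lemma \ref{prop} applies to $v$.

Planar sets can be unrolled along an orbit. For $\rho\in S$ let $\Phi(t,s,\alpha)$ be the vector obtained by transporting $\varphi_t\rho$ through the signed distance $s$ along the perpendicular geodesic and then turning it through the angle $\alpha$. We regard $(t,s,\alpha)$ as a unit vector at the point $(t,s)$ of the strip $|s|<\de$. The map $\Phi$ is induced by a local isometry of this strip, cut along a discrete family of vertical segments where the perpendicular runs into a cone point $P$. On the two sides of such a cut, the composition of this isometry with $p$ is one and the same rigid motion. So if $F$ is planar at $P$, the set $\Phi^{-1}(F)$ extends across the cut as a copy of $F_P$. Denote the extended set by $F^\rho$. It is defined near $(t,s)$ provided that $F$ is planar at any cone point which corresponds to a point of the segment from $(t,0)$ to $(t,s)$.

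The set $F^\rho$ is closed. If $F$ is invariant under the geodesic flow on $X^\circ$, then $F^\rho$ is invariant under motion along straight lines in the strip. Replacing $\rho$ by $\varphi_t\rho$ shifts $F^\rho$ along the strip. Replacing $\rho$ by a nearby vector changes $F^\rho$, near the segment $t=0$, by a small rigid motion.

The next lemma holds also for surfaces without ends.

\begin{lem}\label{side}
Let $m$ be a countable sum of finite $\varphi_t$-invariant measures on $S$, and let $F=\supp m$ be planar at all cone points. Suppose that for $m$-almost every periodic $\rho$
\begin{equation}\label{shift}
(0,s,0)\in F^\rho\quad\text{for all }|s|<\de/2.
\end{equation}
Then $F$ is invariant under parallel transport along all paths in $X^\circ$.
\end{lem}

\begin{proof}
Fix a countable base of open sets in $S$. By Birkhoff's theorem, almost every $\rho\in F$ has the following property. For each set $O\ni\rho$ of the base, the proportion of time which the orbit spends in $O$ during $[0,T]$, and during $[-T,0]$, has a positive limit as $T\to\infty$. We claim that \eqref{shift} holds for each non-periodic $\rho$ with this property.

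Suppose that $(0,s_*,0)\notin F^\rho$, where $0<|s_*|<\de/2$. Then there are $\ep<|s_*|$ and a set $O\ni\rho$ of the base such that
\begin{equation}\label{hole}
(t,s,\alpha)\notin F^\rho\quad\text{if }\varphi_t\rho\in O,\ |s-s_*|\le\ep,\ |\alpha|\le\ep.
\end{equation}
The orbit returns arbitrarily close to $\rho$. So there are $t_n\to\infty$ with $\varphi_{t_n}\rho=\Phi(0,s_n,\alpha_n)$ and $s_n,\alpha_n\to0$. These vectors lie in $F$. Hence $F^\rho$ contains the tangent vectors of the part of the line $s=s_n+t\tan\alpha_n$ inside the strip.

Assume first that $\alpha_n\ne0$ for infinitely many $n$. The line satisfies $|s-s_*|\le\ep$ on an interval of values of $t$. Its endpoints have the same sign and tend to infinity in modulus, and their ratio tends to $(|s_*|+\ep)/(|s_*|-\ep)>1$. By the choice of $\rho$, for large $n$ this interval contains a time $t$ with $\varphi_t\rho\in O$. This contradicts \eqref{hole}.

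So $\alpha_n=0$ for large $n$, and $s_n\ne0$ because $\rho$ is not periodic. The set $Y=\{s:(t,s,0)\in F^\rho\}$ is closed in $(-\de,\de)$, contains $0$ and does not depend on $t$. Comparing $t=0$ with $t=t_n$, we see that $s\in Y$ if and only if $s+s_n\in Y$, as long as both numbers lie in $(-\de,\de)$. Thus $Y$ contains all multiples of $s_n$ in this interval. Letting $n\to\infty$ we get $s_*\in Y$, again a contradiction.

So \eqref{shift} holds almost everywhere, and hence on a dense subset of $F$. Since $F$ is closed, it is invariant under short sideways transport in $X^\circ$. It is also invariant under the flow, and locally every translation is a composition of these two motions.
\end{proof}

\begin{lem}\label{all}
For an admissible sequence, every cone point is transparent.
\end{lem}

\begin{proof}
Glue $X_3$ to its mirror image along the boundary circles. By lemma \ref{prop}, $W$ and its mirror image form a closed invariant set of unit vectors on the resulting compact surface, and its complement is not empty. For the rest of this proof, $S$ and $W$ refer to this surface. Suppose that some cone points are not transparent, and call them {\em opaque}.

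For $\de_1<\de$ let $V$ be the set of $\rho\in S$ such that the perpendicular segment $|s|\le\de_1$ through $\rho$ contains no opaque point, and $(0,s,0)\notin W^\rho$ for $|s|\le\de_1$. This set is open, and it is non-empty if $\de_1$ is small. We shall show that the orbit of almost every $\rho\in V$, with respect to the Liouville measure, stays in $V$.

Developing the surface along all paths from a point $z$ gives countably many images of $z$ and of the cone points in the tangent plane at $z$. Only countably many directions are parallel to a segment joining two of them. So for almost every $\rho$ the orbit is not periodic and misses the cone points, and no two cone points appear in the unrolled strip at the same height $s$. By Poincar\'e's theorem we may also assume that the orbit returns to $V$ at arbitrarily large positive and negative times.

Let $\rho\in V$ be such a vector, and let $\varphi_T\rho\in V$. Suppose that the rectangle with $t$ between $0$ and $T$ and $|s|\le\de_1$ contains opaque points. There are finitely many of them. Choose one, $(t_*,s_*)$, with the smallest $|s_*|$. Then $W^\rho$ is defined along the line $s=s_*$ in the rectangle, except at $t=t_*$. The vectors $(0,s_*,0)$ and $(T,s_*,0)$ are not in $W^\rho$. By invariance, neither is $(t,s_*,0)$ for any $t\neq t_*$ in between. So the opaque point has two dark radial rays which make the angle $\pi$, and this is absurd.

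Hence the rectangle contains no opaque points, and $W^\rho$ is defined in all of it. By invariance again, $\varphi_t\rho\in V$ for all $t$ between $0$ and $T$, as claimed.

The restriction $m$ of the Liouville measure to $V$ is therefore finite, non-zero and invariant, and it gives no mass to periodic vectors. An orbit which stays in $V$ never comes within distance $\de_1$ of an opaque point, as one sees at the moment of closest approach. So $F=\supp m$ is empty over the discs of radius $\de_1$ around these points, and is trivially planar there. Near a transparent point $P$, the set $V$ is the preimage of the set of plane vectors whose sideways shifts by at most $\de_1$ miss $W_P$. That set is invariant under motion along straight lines, so $F$ is planar at $P$ too.

By lemma \ref{side}, applied with a smaller $\de$, the set $F$ contains a vector over every non-conical point. This contradicts its being empty near the opaque points.
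\end{proof}

\section{The oblique case}

Call a sequence $f$ {\em undiffracted} if $\|f\|_{L^2(X_1)}=1$, $f$ has the form \eqref{end} in the ends, and for some small $r_0>0$ the following holds: \eqref{planar} is satisfied at every cone point with suitable plane solutions $v$, and $(\De+k^2)f=0$ outside the discs $r\le r_0/2$. By lemmas \ref{corner} and \ref{all}, {\em every admissible sequence is undiffracted}.

We use the basic properties of semiclassical measures \cite[Chapter 5]{Zw}. Let $g$ be locally bounded in $L^2$ on a plane domain, and let $(\De+k^2)g\to0$ locally in $L^2$. Then along a subsequence $\langle a(z,D/k)g,g\rangle\to\int a\,d\mu$ for test symbols $a$, where $\mu$ is a measure on the unit vectors which is invariant under motion along straight lines. The measures $|g|^2dz$ converge weakly to the projection of $\mu$. Changing $g$ by $o(1)$ in $L^2$, or by constant factors of modulus one, does not change $\mu$.

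\begin{lem}\label{spread}
An undiffracted sequence has a subsequence with a non-zero semiclassical measure $\mu$ on $S$. The support of $\mu$ is invariant under parallel transport, and over the parts $x>2$ of the ends it contains only vectors $\pm\di_y$. Moreover,
\begin{equation}\label{obs}
\liminf\|f\|_{L^2(\omega)}>0\quad\text{for every non-empty open }\omega\subset X.
\end{equation}
\end{lem}

\begin{proof}
Pass to a subsequence for which $f$ has a measure $\mu$ on $S$, and the solution $v$ at each cone point $P$ has a measure $\mu_P$. By \eqref{planar}, $\mu$ is the pull-back of $\mu_P$ near $P$. So $F=\supp\mu$ is planar at $P$, with $F_P=\supp\mu_P$. Since $\varphi_t$ is one-to-one and $p$ turns it into motion along straight lines, $\mu$ is $\varphi_t$-invariant. Being invariant, $\mu_P$ gives no mass to the vectors over $0$. Thus no mass is lost at the cone points, and $\mu\ne0$.

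By \eqref{coef}, $\di_xf$ is bounded in $L^2(2<x<R)$ for each $R$. So $k^{-1}\di_xf\to0$ there, and $F$ contains only vectors $\pm\di_y$ for $x>2$. It follows that the restrictions of $\mu$ to $X_3$ and to the sets $X_{n+1}\setminus X_n$, $n\ge3$, are finite invariant measures. To apply lemma \ref{side}, it remains to verify \eqref{shift} for $\rho\in F$ of period $T$.

Pull $f$ back to the strip along the orbit of $\rho$. By \eqref{planar}, near every point of the strip, including the cuts, the result is exponentially close in $L^2$ to an exact solution. The differences of these local solutions are exponentially small together with their derivatives. Patch them by a $T$-periodic partition of unity. We get a function $G$ on $\R\times I$, $I=(-7\de/8,7\de/8)$, such that $G(t+T,s)$ differs from $G(t,s)$ by a constant factor of modulus one, and $(\De+k^2)G$ is exponentially small in $L^2$ over a period. The semiclassical measure of $G$ has support $F^\rho$.

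Suppose that $(0,s_*,0)\notin F^\rho$ with $|s_*|<\de/2$. By invariance and periodicity there is a small $\ep>0$ such that $F^\rho$ contains no vectors with $|s-s_*|\le 2\ep$ and $|\alpha|\le\ep$. Let $J=(s_*-\ep,s_*+\ep)$. Take $\psi\in C_0^\infty(\cos\ep,2)$ with $\psi(1)=1$, and put $H=\psi(D_t/k)G$. Then $H\to0$ in $L^2((0,T)\times J)$.

Let $I'=(-\de/4,\de/4)$. For $\Lambda\ge1$, all real $\lambda$ and all $g\in H^2(I)$ we have
\begin{equation}\label{ode}
\|g\|_{L^2(I')}\le C_\Lambda\bigl(\|g\|_{L^2(J)}+\|g''+\lambda g\|_{L^2(I)}\bigr)+C\Lambda^{-1/2}\|g\|_{L^2(I)},
\end{equation}
with $C$ independent of $\Lambda$. For $\lambda\ge-\Lambda$ this follows by variation of constants. Indeed, the kernel $\sin(s\sqrt\lambda)/\sqrt\lambda$ is uniformly bounded, and solutions of the homogeneous equation satisfy $\|g\|_{L^2(I)}\le C_\Lambda\|g\|_{L^2(J)}$. For $\lambda<-\Lambda$, take a real $\chi\in C_0^\infty(I)$ equal to $1$ on $I'$, multiply $g''+\lambda g$ by $\chi^2\bar g$ and integrate by parts. This gives $|\lambda|\,\|\chi g\|^2\le C\|g''+\lambda g\|\,\|g\|+C\|g\|^2$, and \eqref{ode} follows.

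Apply \eqref{ode} to each Fourier coefficient of $H$ with respect to $t$, and add the squares. Letting first $k\to\infty$ and then $\Lambda\to\infty$, we find that $H\to0$ in $L^2((0,T)\times I')$. Since $\psi(1)=1$, this means that $(0,0,0)\notin F^\rho$, contrary to $\rho\in F$. So \eqref{shift} holds, and by lemma \ref{side} the set $F$ is invariant under parallel transport.

In particular, $F$ contains a vector over every point of $X^\circ$. Since this applies to every subsequence, \eqref{obs} follows.
\end{proof}

We call $X$ {\em rectangular} if there is a vector in $S$ whose parallel transport, along every path in $X^\circ$ finishing in the part $x>2$ of an end, equals $\pm\di_y$. Otherwise $X$ is {\em oblique}. For a waveguide, the first case means that all the half-strips are parallel and every side is parallel or perpendicular to them.

Suppose that there are non-zero non-radiating solutions of arbitrarily high frequency. After normalisation they form an admissible, and hence undiffracted, sequence. Any vector in the support of its measure shows, by lemma \ref{spread}, that $X$ is rectangular. So on an oblique surface all non-radiating solutions of high frequency vanish, and theorem \ref{surf} is proved in this case.

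\section{The rectangular case}

The previous argument cannot suffice here, because $\cos ky$ may satisfy the boundary conditions exactly, or with an arbitrarily small error. Differentiating along the ends removes this wave, at the price of negative orders in \eqref{bessel}.

The holonomy of $X^\circ$ consists of rotations through $0$ and $\pi$. We pass, if necessary, to the double cover on which it is trivial, and lift the bundles and the solutions. Then $X^\circ$ carries parallel orthonormal vector fields $\di_1,\di_2$, all cone angles are multiples of $2\pi$, and in each end $\di_1=\pm\di_x$ and (for a suitable orientation of $y$) $\di_2=\di_y$. An end is {\em right} if $\di_1=\di_x$ and {\em left} otherwise.

Assume that theorem \ref{surf} is false. Then there are non-radiating solutions $u$ with $k\to\infty$ and $w:=\di_1u\ne0$. We normalise them by $\|w\|_{L^2(X_1)}=1$; no bound on $u$ itself is assumed. Measuring $\theta$ from $\di_1$, we have
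\begin{align*}
(\di_1\pm i\di_2)\bigl(J_\si(kr)e^{\pm i\si\theta}\bigr)&=-kJ_{\si+1}(kr)e^{\pm i(\si+1)\theta},\\
(\di_1\mp i\di_2)\bigl(J_\si(kr)e^{\pm i\si\theta}\bigr)&=kJ_{\si-1}(kr)e^{\pm i(\si-1)\theta}.
\end{align*}
(For $\si=0$ we use the first formula with both signs.) So $w$ has the form \eqref{bessel}. It is therefore admissible, and hence undiffracted. We shall contradict \eqref{obs} by showing that $w$ is negligible far out in one end.

\begin{lem}\label{deriv}
Let $A$ be a polynomial of degree two in $\di_1,\di_2$ with constant coefficients of size $O(k^2)$. If $Aw$ is negligible in $L^2$ on a non-empty open subset of an end, then it is negligible in $L^2$ on every compact subset of $X^\circ$.
\end{lem}

\begin{proof}
Take $r_0$ so small that $w$ satisfies \eqref{planar} in discs of radius $2r_0$, and that these discs miss the given compact set and the ends. Put $g=Aw$ outside the discs $r\le r_0/2$, and $g=(Av)\circ p$ inside them. This makes sense because the cone angles are multiples of $2\pi$. By interior estimates, $g$ satisfies \eqref{planar} with the plane solutions $Av$. It has the form \eqref{end} in the ends.

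If $\|g\|_{L^2(X_1)}\ge k^{-N}$ along a subsequence, then $g/\|g\|_{L^2(X_1)}$ is undiffracted and tends to zero on an open set. This contradicts \eqref{obs}. So $g$ is negligible on $X_1$, and hence on each $X_R$.
\end{proof}

Changing the sign of $\di_1$ if necessary, we may assume that there is a left end. The flow of $\di_1$ preserves area, and only countably many of its orbits meet cone points. Since $X_3$ has finite area, almost every orbit which enters $X_3$ through a left end leaves it, necessarily through a right end. Fix one such orbit which misses the cone points. Together with its neighbours it gives a rectangle $Q=[0,T]\times I$, isometrically immersed in $X^\circ$. The side $\{0\}\times I$ lies on the circle $x=3$ of a left end, and the side $\{T\}\times I$ on the circle $x=3$ of a right end.

In this right end write $u=u_++u_-+u'$. Here $u_+$ is the term of \eqref{end} with the least $\eta=\eta_+\ge k$, and $u_-$ is the term with the greatest $\eta=\eta_-\le-k$. Let $\ka_\pm\ge0$ be their exponents. Every term of $u'$ has $\ka_\eta\ge c\sqrt k$. The estimate \eqref{coef} for $w$ reads $\sum\ka_\eta^2|c_\eta|^2e^{-2\ka_\eta}\le C$. Therefore $u'$ and all its derivatives are negligible for $x\ge2$. We use the same notation, with tildes, in the left end. Then
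\[
\di_1u_\pm=-\ka_\pm u_\pm,\quad \di_2u_\pm=i\eta_\pm u_\pm,\quad
\di_1\tilde u_\pm=\tilde\ka_\pm\tilde u_\pm,\quad \di_2\tilde u_\pm=i\tilde\eta_\pm\tilde u_\pm .
\]

The operator $A=(\di_1+\ka_+)(\di_2-i\eta_-)$ annihilates both $u_+$ and $u_-$. So $Au$ and $Aw=\di_1Au$ are negligible for $x\ge2$ in the right end. By lemma \ref{deriv}, $\di_1Au$ is negligible in $L^2(Q)$. Integrating along $Q$ from the right end, we see that $Au$ is negligible in $L^2(\{0\}\times I)$. On this segment, up to a negligible term,
\[
Au=i(\tilde\ka_++\ka_+)(\tilde\eta_+-\eta_-)\,\tilde u_++i(\tilde\ka_-+\ka_+)(\tilde\eta_--\eta_-)\,\tilde u_- .
\]
The two summands are multiples of $e^{i\tilde\eta_+y}$ and $e^{i\tilde\eta_-y}$. These are asymptotically orthogonal on $I$, because $\tilde\eta_+-\tilde\eta_-\ge2k$. Hence each summand is negligible. Since $\ka_+\ge0$ and $\tilde\eta_+-\eta_-\ge2k$, it follows that $\tilde\ka_+\tilde u_+$ is negligible on the segment. Its modulus does not depend on $y$ and does not increase with $x$, so it is negligible for all $x\ge3$ in the left end.

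The operator $(\di_1+\ka_-)(\di_2-i\eta_+)$ gives the same conclusion for $\tilde\ka_-\tilde u_-$. Thus
\[
w=\tilde\ka_+\tilde u_++\tilde\ka_-\tilde u_-+\di_1\tilde u'
\]
is negligible for $x\ge3$ in the left end, which contradicts \eqref{obs}. This completes the proof of theorem \ref{surf}, and with it that of theorem \ref{main}.

\end{document}
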